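# Composable Sampling Sketches for Superlinear Functions of Frequencies

Claude

*Autonomous unpublished manuscript*

## Abstract

We study composable sketches that sample keys from distributed, unaggregated data according to a power $\nu^p$ of their frequency. For $p\le1$, a sample of $k$ keys is known to require only $O(k)$ words. For $1<p\le2$, all known composable samplers are linear sketches with a logarithmic overhead. We determine exactly when this overhead is needed. Over a universe of $n$ keys, the optimal size of an approximate sampler is $\Theta(k\log n)$ bits for every fixed $0<p<2$, and $\Theta(k\log^3n)$ bits for $p=2$. We also prove that finding the $\ell_2$ heavy hitters with a composable sketch takes $\Theta(\varepsilon^{-2}\log^2n)$ bits. Thus CountSketch is optimal among all composable sketches, even on data without deletions, although streaming algorithms beat it by a logarithmic factor. The bounds hold for polynomial ranges of $k$ and $1/\varepsilon$, in the model with shared random hash functions.

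## 1 Introduction

A large dataset often consists of key-value *elements* spread over many machines. The *frequency* $\nu_x$ of a key $x$ is the total value of its elements. A small sample of keys, drawn with probabilities roughly proportional to a weight $f(\nu_x)$, lets us estimate the weight of subsets of keys that are specified later. We would like to obtain such a sample without building a table of all frequencies. A *composable* (or *mergeable*) sketch allows this: each machine summarizes its own elements, and the summaries are merged in any order.

Cohen and Geri [9] showed that when $f$ is concave and sublinear, a composable sketch with $O(k)$ entries in expectation yields a near-optimal sample of $k$ keys. The sketch is then about as small as its output. We ask how far this extends beyond concave functions.

**Superlinear Functions.** The basic superlinear weights are the moments $f(\nu)=\nu^p$ with $1<p\le2$. They emphasize frequent keys, and $p=2$ is closely tied to $\ell_2$ heavy hitters. As noted in [9], linear sketches handle these weights, but with a logarithmic overhead.

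That overhead is necessary when elements can be deleted [15, 19]. It can be reduced when all elements are positive and arrive in a single stream [5, 16]. The streaming algorithms, however, use earlier elements to decide how to treat later ones, so their states cannot be merged. For composable sketches of positive data, no lower bound beyond the size of the output was known to us.

**Our Contribution.** We close this gap. A *$\gamma$-sample of size $k$* includes each key with at least $\gamma$ times its ideal probability (Definition 2.2).

**Theorem 1.1.** *Fix $0<\gamma\le1/2$ and let $1\le k\le n^{1/50}$. The smallest composable sketch that produces a $\gamma$-sample of size $k$ by the weights $\nu_x^p$ has $\Theta(k\log n)$ bits for each fixed $0<p<2$, and $\Theta(k\log^3n)$ bits for $p=2$.*

**Theorem 1.2.** *For $n^{-1/100}\le\varepsilon\le1/2$, the smallest composable sketch that finds the $\varepsilon$-heavy hitters in $\ell_2$ has $\Theta(\varepsilon^{-2}\log^2n)$ bits.*

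The new parts are the upper bound for $1<p<2$ and the two lower bounds for $p=2$. The table gives sizes in bits for one sample and constant accuracy.

| Task | One stream | Previous composable | Optimal composable |
|---|---|---|---|
| Sampling, $1<p<2$ | $\tilde O(\log n)$ [16] | $O(\log^2n)$ [15] | $\Theta(\log n)$ |
| Sampling, $p=2$ | $\tilde O(\log^2n)$ [16] | $O(\log^3n)$ [13] | $\Theta(\log^3n)$ |
| $\ell_2$ heavy hitters | $O(\log n)$ [5] | $O(\log^2n)$ [8] | $\Theta(\log^2n)$ |

So sketches of $O(k)$ words exist well beyond concavity, and they stop at the second moment. At that point composability has a provable cost relative to streaming. Our lower bounds apply to arbitrary nonlinear sketches, and they use at most $n$ elements, each of value $1$.

Our size bound for $p<2$ holds in the worst case, for every order of merges. The sampler draws with replacement, and each draw is correct up to any desired constant total variation distance. Like [9], it assumes shared random hash functions. We do not optimize running time.

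Section 2 gives the definitions and two probabilistic lemmas. We then develop two building blocks. Section 3 limits what one pass over random data can remember about a sum of vectors. Section 4 constructs a *merge clock*, which measures how much a frequency vector has changed across merges. Section 5 uses the clock to build the sketch for $p<2$, and Section 6 proves the lower bounds.

**Related Work.** Composable summaries were studied as a model in [2, 11]. Pettie and Wang [17] sharpened [9] to an exact two-word sampler for Bernstein functions. Cohen, Pagh and Woodruff [10] obtained samples without replacement for $p\le2$ from heavy-hitter sketches. Swartworth and Woodruff [19] proved that linear sketches for $\ell_2$ sampling need $\Omega(\log^2n)$ dimensions, and extended this to streams with deletions.

The closest work is by Jayaram and Woodruff [14]. By randomly rounding a linear sketch, they find $\ell_2$ heavy hitters with messages of $O(\varepsilon^{-2}\log n\,(\log\log n+\log D+\log\frac1\varepsilon))$ bits in a network of diameter $D$. They point out that the streaming algorithm BPTree [5] cannot be used in that setting. Our upper bound also rounds a linear sketch, and it removes the dependence on depth for norms below $\ell_2$. Our lower bound shows that for $\ell_2$ a logarithmic loss is unavoidable.

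Section 3 is a basis-free vector version of the coin-problem bound of Braverman, Garg and Woodruff [6], and follows their idea of adding information over time scales (see also [7]). Their heavy-hitter lower bound uses deletions. Bounding a distributed test through a $\chi^2$ operator is in the spirit of [1]. Our sketch borrows the logarithmic method [4], unbiased quantization [3], nets for increasing vectors [5], Hölder-invertible random projections [12], and exponential scaling [13, 18].

## 2 Preliminaries

Keys belong to $[n]$, with $n$ sufficiently large. Values are positive integers whose total is at most $m=n^{O(1)}$. The frequency vector is $\nu$. We write $a\lesssim b$ for $a=O(b)$. Constants may depend on $p$, $q$, $\gamma$ and the exponent of $m$. Entropies are in nats.

### 2.1 Composable Sketches

**Definition 2.1.** A *composable sketch of size $s$* has at most $2^s$ states. It has operations to initialize a state, process an element, merge two states, and produce an output. An operation sees its arguments, a shared random string that is not counted in the size, and fresh private coins. The output guarantee must hold for every dataset and every order of operations chosen independently of this randomness.

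We view a computation as a binary *merge tree* with the elements at its leaves. We write $\nu^v$ for the frequency vector of the elements below a node $v$. For nonnegative vectors and $q\ge1$ we often use
$$\|a+b\|_q^q\ge\|a\|_q^q+\|b\|_q^q. \tag{1}$$

### 2.2 Samples and Heavy Hitters

**Definition 2.2.** A *$\gamma$-sample of size $k$* by the weights $\nu_x^p$ is a random set $S$ of at most $k$ keys such that, for every $x$,
$$\Pr[x\in S]\ge\gamma\min\{1,\;k\nu_x^p/\|\nu\|_p^p\}.$$

Taking $k$ independent exact draws gives $\gamma=1-1/e$. Hence $k$ independent draws that each return $x$ with probability at least $0.9\,\nu_x^p/\|\nu\|_p^p$ give $\gamma\ge1/2$.

A sketch *finds the $\varepsilon$-heavy hitters in $\ell_2$* if it outputs $O(\varepsilon^{-2})$ keys that, with probability at least $2/3$, include every $x$ with $\nu_x\ge\varepsilon\|\nu\|_2$.

Two known linear, hence composable, sketches supply our upper bounds for $p=2$.

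- CountSketch [8] finds the $\varepsilon$-heavy hitters with $O(\varepsilon^{-2}\log^2n)$ bits.
- For any constants $c,\delta>0$, the sampler of [13] uses $O(\log^3n)$ bits, fails with probability at most $\delta$, and otherwise returns $x$ with probability $\nu_x^2/\|\nu\|_2^2\pm n^{-c}$. For large $c$ the additive term is negligible, since nonzero probabilities are at least $m^{-2}$.

### 2.3 Two Probabilistic Lemmas

**Lemma 2.3.** *Let $X=(X_1,\dots,X_N)$ have independent coordinates, and let $Z$ take at most $2^s$ values, $s\ge1$. Let $\kappa(z)$ be the KL divergence of the law of $X$ given $Z=z$ from the law of $X$. Then $\mathsf E\kappa(Z)=I(X;Z)\le s$, and the following hold.*

*(a) If the real variables $\psi_j(X_j)$ have mean zero, variance at most $\sigma^2$ and magnitude at most $B$, then for every $z$,*
$$\mathsf E\Big[\sum_j\psi_j(X_j)\,\Big|\,Z=z\Big]\le2\sigma\sqrt{N\kappa(z)}+B\kappa(z).$$

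*(b) If the Euclidean vectors $\xi_j(X_j)$ have mean zero, covariance at most $\sigma^2I$ and norm at most $B$, then*
$$\mathsf E\Big\|\mathsf E\Big[\sum_j\xi_j(X_j)\,\Big|\,Z\Big]\Big\|^2\lesssim N\sigma^2I(X;Z)+B^2s^2.$$

**Lemma 2.4.** *Let $P'$ have density $1+u+w$ with respect to $P$, where $\mathsf E_Pu^2\le\chi$ and $\mathsf E_P|w|\le\eta$. For every event $\mathcal E$ on $K$ independent draws,*
$$P'^K(\mathcal E)\le2K\eta+\exp\big(K(2\chi+3\eta)\big)\sqrt{P^K(\mathcal E)}.$$

Both are proved in Appendix A.

## 3 Remembering a Sum in One Pass

An $s$-bit summary of $L$ independent vectors can explain about $Ls$ of the variance of their sum, for example by storing the signs of $s$ coordinates. A summary that is computed in one pass explains a logarithmic factor less.

**Theorem 3.1.** *Let $X_1,\dots,X_L$ be i.i.d., with $L$ sufficiently large. Let $M_0$ be constant, and let each $M_j$ be a function of $(M_{j-1},X_j)$ that takes at most $2^s$ values, $s\ge1$. Let $\xi(X_j)$ be a vector of any finite dimension with mean zero, covariance at most $I$ and norm at most $B$. If $B^2s\le\sqrt L$, then*
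$$\mathsf E\Big\|\mathsf E\Big[\sum_{j=1}^L\xi(X_j)\,\Big|\,M_L\Big]\Big\|^2\lesssim\frac{Ls}{\ln L}.$$

The transition functions may differ from step to step. The proof is in Appendix B.

## 4 The Merge Clock

Our sketch must know when a run of merges has changed the frequency vector only slightly. The merge clock provides this information through one integer $W_v$ at each node.

At a merge, the child with the larger $W$ is *heavy* and the other is *light*, with ties broken by argument order. Following heavy children splits the tree into *heavy paths*, each of which starts at a leaf. We prepend to each path an *empty node*, with frequency vector $0$ and $W=0$.

**Theorem 4.1.** *There is a composable structure of $O(\log n)$ bits that assigns to every node an integer $1\le W_v\le n^{O(1)}$, which is at least the sum of the integers of its children. For every merge tree, with probability at least $0.9$, every node $v$ and every earlier node $u$ on its heavy path satisfy*
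$$\|\nu^v-\nu^u\|_2\lesssim\|\nu\|_2\Big(\frac{W_v-W_u}{W_{\rm root}}\Big)^{1/10}. \tag{2}$$

The structure keeps a projection of $\nu^v$ to 25 dimensions. It advances $W$ whenever the projection moves by a power of two. Appendix C has the construction and its analysis. Note that $W$ at least doubles from a light child to its parent.

## 5 Sampling Sketch for $p<2$

The main step is a sketch that estimates all frequencies.

**Theorem 5.1.** *Fix $1\le q<2$. For $0<\varepsilon\le1/2$, there is a composable sketch of size $O(\varepsilon^{-2}\log(1/\varepsilon)\log n)$ that outputs $\hat\nu$ with $\|\hat\nu-\nu\|_\infty\le\varepsilon\|\nu\|_q$, with probability at least $2/3$.*

We may assume $\varepsilon\ge1/n$, since otherwise we can store $\nu$. Let $A$ be a shared $d\times n$ matrix of random signs, with $d=\lceil C\varepsilon^{-2}\ln n\rceil$. We approximate $A\nu$ using $O(\log(1/\varepsilon))$ bits per coordinate on average.

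Small contributions need high precision. We therefore collect them in buffers that keep only a small random fraction of the coordinates. This inflates their variance, but for $q<2$ their total squared $\ell_2$ norm is small enough to pay for it.

### 5.1 The Sketch Structure

For a large constant $C'$, set
$$\ell=\lceil C'\log_2(1/\varepsilon)\rceil,\qquad\eta=2^{-\ell},\qquad\ell_0=0,\qquad\ell_c=2^c\ell\ \ (c\ge1),\qquad\omega_c=\eta\,4^{-\ell_{c+1}}.$$
*Epoch $h$* is the range $[2^h,2^{h+1})$ of clock values. Its *level-$c$ intervals* are its consecutive parts of length $2^{h-\ell_c}$.

The state consists of the clock and at most one *buffer* $B_c$ for each level $c$. We use two unbiased operations.

- **Masking.** When buffer $c$ is opened, it starts at zero and draws a fresh residue modulo $4^c$. Its mask $\Pi$ multiplies the coordinates in that residue class by $4^c$ and sets the others to zero. Thus $\mathsf E\Pi y=y$ and $\mathsf E\|\Pi y\|_2^2=4^c\|y\|_2^2$.
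- **Rounding.** Let $y$ be an integer vector on the $d'$ coordinates kept by the mask. Take the largest $g\ge0$ with $d'4^g\le\omega\|y\|_2^2$, or $g=0$ if there is none or $d'=0$. Then $\mathrm{Round}_\omega(y)$ rounds each coordinate independently and without bias to a neighboring multiple of $2^g$. The squared error is always at most $\omega\|y\|_2^2$. The result is $2^g$ times an integer vector of norm $O(\sqrt{d'/\omega})$, and that vector takes $O(d'\log(2/\omega))$ bits.

To *insert* $y$ into buffer $c$, set $B_c\leftarrow\mathrm{Round}_{\omega_c}(B_c+\Pi y)$.

> **Algorithm 1.**
>
> *Single element $(x,\mathit{val})$.* Start the clock. Open buffer $0$ and insert $\mathit{val}$ times column $x$ of $A$.
>
> *Merge.* Merge the clocks. Let $W'$ be the value of the heavy child and $W$ the new value.
>
> 1. If $W'$ and $W$ lie in different epochs, discard all buffers of both children and insert their sum into a new buffer $0$.
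> 2. Otherwise, let $c$ be the largest level at which $W'$ and $W$ share an interval. Discard all buffers of the light child and the buffers of level greater than $c$ of the heavy child. Insert their sum into buffer $c$ of the heavy child, opening it if needed. Keep the other buffers of the heavy child.
>
> *Output.* Let $Y$ be the sum of all buffers. Return $\hat\nu=A^{\top}Y/d$.

### 5.2 Analysis

Fix the randomness of the clock, and let $h_*$ be the epoch of the root. A *batch* $P$ is a buffer from its opening until it is discarded or the computation ends. Its *type* $(h,c)$ is its epoch and level. Its *parent* is the batch into which it is inserted when discarded. This forest does not depend on $A$, the masks or the roundings. Let $\nu^P$ be the frequency vector of the elements that flow into $P$.

**Lemma 5.2.** *Let $P$ have type $(h,c)$.*

*(a) $P$ receives at most $2^{\ell_{c+1}}$ insertions.*

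*(b) If its parent has type $(h^+,c^+)$, then either $h^+=h$ and $c^+<c$, or $h^+-h\ge\max\{1,\ell_{c^+}\}$. In particular, batches of the same type contain disjoint sets of elements.*

*(c) If (2) holds, then $\|\nu^P\|_2\lesssim\|\nu\|_2\,2^{-(h_*-h+\ell_c)/10}$.*

*Proof.* While $P$ is open, the clock stays in one level-$c$ interval. Successive insertions occur in distinct level-$(c+1)$ intervals. This gives (a).

If $P$ is discarded from a heavy child, (b) is immediate from the two merge rules. If it is discarded from a light child, the clock doubles, so $h^+>h$. When also $c^+\ge1$, we have $2^h\le W-W'<2^{h^+-\ell_{c^+}}$. In all cases, no batch has an ancestor of its own type.

For (c), let $v$ be the node of the last insertion into $P$. If $c\ge1$, let $u$ be the first node on the heavy path of $v$ whose clock lies in the same level-$c$ interval. No buffer of level at least $c$ is open at $u$, so $\nu^P\le\nu^v-\nu^u$ coordinatewise. If $c=0$, let $u$ be the empty node. In both cases $W_v-W_u<2^{h-\ell_c+1}$, and (2) applies. ∎

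**Lemma 5.3.** *Let $\beta=(2-q)/20$. If (2) holds, then $\mathsf E\|Y-A\nu\|_2^2\lesssim2^{-\beta\ell}d\|\nu\|_q^2$.*

*Proof.* Let $\mathrm{Err}(P)$ be the expected squared distance between the final content of $P$ and $A\nu^P$. Put $\lambda_c=4^ce^\eta$. We first show that a batch of level $c$ satisfies
$$\mathrm{Err}(P)\le\lambda_c\sum_{P'\text{ child of }P}\mathrm{Err}(P')+(\lambda_c-1)\,d\|\nu^P\|_2^2. \tag{3}$$

Write the $i$-th inserted vector as $A\mu_i+\zeta_i$, where $\mu_i$ is its frequency vector. Given $A$, the errors $\zeta_i$ have mean zero and are independent of each other and of the mask $\Pi$ of $P$. Let $\Delta_i$ be the content after $i$ insertions minus $\Pi A(\mu_1+\dots+\mu_i)$. It has mean zero given $A$ and $\Pi$. Since $\mathsf E\|A\mu\|_2^2=d\|\mu\|_2^2$ and $0\le\mu_1+\dots+\mu_i\le\nu^P$,
$$\mathsf E\|\Delta_i\|_2^2\le(1+\omega_c)\big(\mathsf E\|\Delta_{i-1}\|_2^2+4^c\,\mathsf E\|\zeta_i\|_2^2\big)+\omega_c4^cd\|\nu^P\|_2^2.$$
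By Lemma 5.2(a), the product of all the factors $1+\omega_c$ is at most $e^\eta$. Unrolling the recursion and adding $\mathsf E\|(\Pi-I)A\nu^P\|_2^2=(4^c-1)d\|\nu^P\|_2^2$ gives (3).

For $C'$ large, $\lambda_0\lambda_1\cdots\lambda_c\le2^{\beta\max\{1,\ell_c\}}$ for every $c$. Apply (3) throughout the forest. By Lemma 5.2(b), the ancestors of $P$ in later epochs contribute a factor of at most $2^{\beta(h_*-h)}$. Its ancestors in the same epoch contribute at most $\lambda_0\cdots\lambda_{c-1}$. Hence the coefficient of $d\|\nu^P\|_2^2$ in $\mathsf E\|Y-A\nu\|_2^2$ is at most
$$2\eta\,2^{\beta(h_*-h)}\ \text{ if }c=0,\qquad 2^{\beta(h_*-h+\ell_c)}\ \text{ if }c\ge1.$$
On the other hand, (1) and Lemma 5.2(b,c) show that the batches of type $(h,c)$ satisfy
$$\sum_P\|\nu^P\|_2^2\le\max_P\|\nu^P\|_2^{2-q}\sum_P\|\nu^P\|_q^q\lesssim\|\nu\|_q^2\,2^{-2\beta(h_*-h+\ell_c)}.$$
Summing over types gives $O\big(d\|\nu\|_q^2(\eta+\sum_{c\ge1}2^{-\beta\ell_c})\big)$, as claimed. ∎

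*Proof of Theorem 5.1.* By Hoeffding's inequality, $\|A^\top A\nu/d-\nu\|_\infty\le\varepsilon\|\nu\|_2/2$ with probability at least $0.99$. By Cauchy–Schwarz,
$$\|A^\top(Y-A\nu)/d\|_\infty\le\|Y-A\nu\|_2/\sqrt d.$$
Given (2), Lemma 5.3 and Markov's inequality make this at most $\varepsilon\|\nu\|_q/2$ with probability at least $0.9$. The total failure probability is below $1/3$.

For the size, an open buffer has $\ell_c\le\log_2W=O(\log n)$, so there are $O(\log\log n)$ buffers. Apart from its exponent $g$, buffer $c$ takes $O((d4^{-c}+1)\ell_{c+1})$ bits. These add up to $O(d\ell+\log n)$.

It remains to bound the exponents. The norm of a batch is always at most $4^c(1+\sqrt{\omega_c})^{2^{\ell_{c+1}}}\le4^ce$ times the sum of the norms of its inputs. By Lemma 5.2(b), the product of these factors along a chain that starts at a leaf is $2^{O(h_*+1)}=n^{O(1)}$. So each $g$ is $O(\log n)$ and takes $O(\log\log n)$ bits. ∎

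### 5.3 Producing a Sample

**Theorem 5.4.** *Fix $0<p<2$. For $0<\varepsilon\le1/2$, there is a composable sketch of size $\varepsilon^{-O(1)}\log n$ that returns each key $x$ with probability at least $(1-\varepsilon)\nu_x^p/\|\nu\|_p^p$.*

*Proof.* Again assume $\varepsilon\ge1/n$. Let $q=1+p/2$ and $F=\|\nu\|_p^p$. Hash each key to an independent $E_x\sim\mathrm{Exp}(1)$ and put $z_x=\nu_xE_x^{-1/p}$. The maximizer $x^*$ of $z$ equals $x$ with probability $\nu_x^p/F$.

Condition on $x^*$ and let $T=z_{x^*}^{-p}$. Then $FT\sim\mathrm{Exp}(1)$. For every other key $y$ in the data,
$$(z_y/z_{x^*})^p=\big(1+E'_y/(\nu_y^pT)\big)^{-1},$$
where the $E'_y\sim\mathrm{Exp}(1)$ are independent of each other and of $T$. Each of the following fails with probability $O(\varepsilon)$.

1. $\varepsilon\le FT\le1/\varepsilon$.
2. $z_y^p\le z_{x^*}^p/(1+\varepsilon)$ for all $y\ne x^*$. The failure probability is at most $\mathsf E[\varepsilon FT]=\varepsilon$.
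3. $\|z\|_q^q\le(1+1/\varepsilon)z_{x^*}^q$. This follows from Markov's inequality, because $\mathsf E\sum_{y\ne x^*}(z_y/z_{x^*})^q\le\mathsf E[FT]\int_0^\infty(1+u)^{-q/p}du=O(1)$.

Multiply each value of key $y$ by the integer $\lceil N\min\{E_y^{-1/p},N\}\rceil$, where $N$ is a sufficiently large power of $mn$. Under the first event no key in the data is truncated. The scaled frequencies then differ from $Nz$ by at most $m$ in $\ell_1$, which is negligible compared with $\varepsilon Nz_{x^*}$.

Apply Theorem 5.1 to the scaled elements, with error a small constant times $\varepsilon^2$. Take the coordinatewise median of $O(\log(1/\varepsilon))$ copies and return the key with the largest estimate. By the second and third events, this is $x^*$ with conditional probability $1-O(\varepsilon)$. Rescaling $\varepsilon$ finishes the proof. ∎

Taking $k$ independent copies with $\varepsilon=0.1$ proves the upper bound for $p<2$ in Theorem 1.1.

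## 6 Lower Bounds

The hard instance hides a key in many blocks of random keys. Each block is sketched in one pass. The blocks are merged in groups, and then the groups are merged.

All blocks run the same procedure independently, because they cannot know which other blocks they will meet. We show that what survives the merging of a group is essentially a linear statistic in one subspace common to all blocks. Theorem 3.1 then limits that statistic.

Throughout this section,
$$\Gamma=\lfloor n^{1/40}\rfloor,\qquad r=\Gamma^5,\qquad L=\lfloor\sqrt n/10\rfloor\ge\Gamma^{18},\qquad\ln n\le s\le\Gamma.$$
The restriction on $s$ is harmless. Larger sketches already satisfy our lower bounds, and smaller ones can be padded.

### 6.1 Finding a Planted Key

A *block procedure* reads keys $X_1,\dots,X_L$ in order and keeps one of $2^s$ states between steps. It may consult the step number and its own independent random string at no cost. From its last state and that string it outputs $Y$, which lies in a fixed set of $2^s$ values.

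Let $t\le25L$ be a multiple of $r$. We run the procedure independently on $t$ blocks and split the outputs into $K=t/r$ groups. A fixed randomized map, applied independently to each group, produces a summary $Z$ with at most $2^s$ values. An arbitrary decoder maps the $K$ summaries to a set $S$ of at most $\sqrt n$ keys.

In the *null experiment* all keys are independent and uniform. To *plant $x$ at rate $\alpha$*, independently in each block and with probability $\alpha$, overwrite one uniformly random position with $x$.

**Theorem 6.1.** *There are numbers $\chi_x\ge0$ with $\mathsf E_x\chi_x\lesssim ts/(L\ln n)$ such that, for every $\alpha\in[0,1]$, a uniformly random key $x$ planted at rate $\alpha$ satisfies*
$$\Pr[x\in S]\le\Pr_x[\alpha^2\chi_x\ge\ln n]+O(1/\Gamma).$$

*Proof.* Expectations over $Y$ and $Z$ refer to the null experiment. Norms and inner products of functions of $x$ refer to the uniform probability measure on $[n]$. Put $\theta=s/L$ and $\beta=\Gamma\theta$.

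**Step 1: the likelihood ratio of a block.** Let $Q$ be the null law of $Y$. Replace each output $y$ with $Q(y)<2^{-s}L^{-3}$ by the most likely output. When the planted key is uniform, each block still has marginal law $Q$. So this replacement changes $\Pr[x\in S]$ by at most $tL^{-3}$. We may therefore assume $\ln(1/Q(y))\le4s$ on the support.

Let $\pi_y(x)=\frac1L\sum_j\Pr[X_j=x\mid Y=y]$ and $g_x(y)=n\pi_y(x)-1$. By Bayes' rule, planting $x$ at rate $\alpha$ gives $Y$ the law $Q\cdot(1+\alpha g_x)$. In particular $\mathsf Eg_x(Y)=0$.

The law of $(X_1,\dots,X_L)$ given $Y=y$ has divergence at most $\ln(1/Q(y))$ from uniform. By superadditivity and convexity of divergence, $\pi_y$ has divergence at most $4\theta$ from uniform. Since $(1+u)\ln(1+u)-u\ge\frac13\min\{u^2,|u|\}$ for $u\ge-1$, every $y$ satisfies
$$\mathsf E_x\min\{g_x(y)^2,|g_x(y)|\}\le12\theta. \tag{4}$$

Write $g_x=b_x+c_x$, where $b_x$ and $c_x$ are $g_x\mathbf1[|g_x|\le1]$ and $g_x\mathbf1[|g_x|>1]$, each with its mean over $Y$ subtracted. Let $b(y)$ denote the function $x\mapsto b_x(y)$, and similarly for $c$ and $g$. By (4), for every $y$,
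$$\|b(y)\|_2^2\lesssim\theta,\qquad\|c(y)\|_1\lesssim\theta. \tag{5}$$

Call $x$ *typical* if $\mathsf E\min\{g_x(Y)^2,|g_x(Y)|\}\le\beta$. By (4), all but an $O(1/\Gamma)$ fraction of the keys are typical. A typical key satisfies
$$\mathsf Eb_x(Y)^2\le\beta,\qquad\mathsf E|c_x(Y)|\le2\beta. \tag{6}$$
From now on, set $g_x=b_x=c_x=0$ for the other keys.

**Step 2: the common subspace.** Let $\varphi_1,\varphi_2,\dots$ be orthonormal eigenfunctions of the covariance operator of $b(Y)$ whose eigenvalues $\sigma_i^2$ exceed $\tau=\theta/\Gamma^3$, spanning all such eigenspaces. Write $b=b^{\rm hi}+b^{\rm lo}$, where $b^{\rm hi}$ is the projection onto their span. Then $b^{\rm lo}(Y)$ has covariance at most $\tau I$.

The variables $\langle b(Y),\varphi_i\rangle/\sigma_i$ are orthonormal, and the inner product of the $i$-th one with $b_x(Y)$ is $\sigma_i\varphi_i(x)$. By Bessel's inequality and (6), the vector $\varphi(x)=(\varphi_i(x))_i$ satisfies
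$$\|\varphi(x)\|^2\le\beta/\tau=\Gamma^4.$$

Let $\xi(x)=\varphi(x)-\mathsf E_{x'}\varphi(x')$. For a uniform key it has covariance at most $I$ and norm at most $2\Gamma^2$. Since $\varphi$ vanishes on keys that are not typical, the definition of $g$ gives
$$\langle\varphi,g(Y)\rangle=\frac1L\,\mathsf E\Big[\sum_j\xi(X_j)\,\Big|\,Y\Big].$$
Condition on the random string of the block and apply Theorem 3.1, which is allowed because $4\Gamma^4s\le\sqrt L$. Jensen's inequality then gives $\mathsf E\|\langle\varphi,g(Y)\rangle\|^2\lesssim\theta/\ln n$. By (5), $\|\langle\varphi,c(y)\rangle\|^2\lesssim\Gamma^4\theta^2\le\theta/\ln n$. Therefore
$$\mathsf E\|b^{\rm hi}(Y)\|_2^2=\mathsf E\|\langle\varphi,b(Y)\rangle\|^2\lesssim\theta/\ln n.$$
Define $\chi_x=32t\,\mathsf E[b_x^{\rm hi}(Y)^2]$. These numbers do not depend on $\alpha$ and have the required mean.

**Step 3: the rest does not survive a group.** For typical $x$, planting gives the group summary the density
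$$\mathsf E\Big[\prod_{j=1}^r\big(1+\alpha b_x(Y_j)+\alpha c_x(Y_j)\big)\,\Big|\,Z\Big].$$
Expand the product. Among the monomials of degree at least two, let $R_x^b$ be the sum of those that use only $b$, and $R_x^c$ the sum of the others. The density is $1+u_x+u'_x+w_x$, where
$$u_x=\mathsf E\Big[\alpha\sum_jb_x^{\rm hi}(Y_j)\Big|Z\Big],\qquad u'_x=\mathsf E\Big[\alpha\sum_jb_x^{\rm lo}(Y_j)+R_x^b\Big|Z\Big],\qquad w_x=\mathsf E\Big[\alpha\sum_jc_x(Y_j)+R_x^c\Big|Z\Big].$$
By Jensen's inequality and independence, $K\,\mathsf Eu_x^2\le\alpha^2\chi_x/32$.

Let $\eta_x=K(\mathsf Eu_x'^2+\mathsf E|w_x|)$. We claim that $\mathsf E_x\eta_x\lesssim1/\Gamma$. There are three contributions, and we use $K\theta\lesssim\Gamma/r$.

- *The low part.* Lemma 2.3(b) and (5) give
$$K\,\mathsf E\Big\|\mathsf E\Big[\sum_jb^{\rm lo}(Y_j)\Big|Z\Big]\Big\|_2^2\lesssim K(r\tau s+\theta s^2)\lesssim1/\Gamma.$$
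- *The part $c$.* For each $z$, let $\psi_z$ be the sign pattern of $\mathsf E[\sum_jc(Y_j)\mid Z=z]$. Apply Lemma 2.3(a) to the variables $\langle\psi_z,c(Y_j)\rangle$, which have mean zero and magnitude $O(\theta)$. Averaging over $z$ gives
$$K\,\mathsf E\Big\|\mathsf E\Big[\sum_jc(Y_j)\Big|Z\Big]\Big\|_1\lesssim K\theta(\sqrt{rs}+s)\lesssim1/\Gamma.$$
- *Higher degrees.* Here $r\sqrt\beta\le\Gamma^{-3}$. The monomials of $R_x^b$ are orthogonal, so (6) gives $\mathsf E(R_x^b)^2\le\sum_{i\ge2}(r\beta)^i\lesssim r^2\beta^2$. By (6) and independence,
$$\mathsf E|R_x^c|\le\sum_{i\ge2}r^i\cdot i\cdot2\beta\,(3\sqrt\beta)^{i-1}\lesssim r^2\beta^{3/2}.$$
Finally, $Kr^2\beta^{3/2}\lesssim\Gamma^8/\sqrt L\le1/\Gamma$.

**Step 4: decoding.** We may assume that the decoder is deterministic, since $\chi_x$ does not depend on it. Let $x$ be typical with $\alpha^2\chi_x<\ln n$. If $\eta_x\le1$, Lemma 2.4 shows that when $x$ is planted,
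$$\Pr[x\in S]\le2\eta_x+e^4n^{1/8}\sqrt{\Pr{}_{\rm null}[x\in S]}.$$
The same bound is trivial if $\eta_x>1$. Since $|S|\le\sqrt n$, the square root has mean at most $n^{-1/4}$ over $x$. Averaging over $x$ proves the theorem. ∎

Once its shared randomness is fixed, any composable sketch fits this setting. It processes each block from the initial state, merges each group in a fixed order, and then merges the groups and produces its output.

We also use a simple fact. The frequency vector of $N\le n$ uniform keys has expected squared norm at most $2N$, so its squared norm is at most $20N$ with probability at least $0.9$.

### 6.2 Heavy Hitters

*Proof of Theorem 1.2.* Let $t$ be the least multiple of $r$ with $t\ge80\varepsilon^2L$. Then $t\le81\varepsilon^2L$ and $tL\le n$. Plant a uniform key $x$ at rate $1$.

We have $\nu_x\ge t$. With probability at least $0.9$,
$$\|\nu\|_2\le\nu_x+\sqrt{20tL}\le\nu_x+t/(2\varepsilon)\le\nu_x/\varepsilon.$$
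So the sketch reports $x$ with probability at least $0.6$. Theorem 6.1 and Markov's inequality, averaged over the shared randomness, give
$$0.6\le O(\varepsilon^2s/\ln^2n)+O(1/\Gamma).$$
Hence $s=\Omega(\varepsilon^{-2}\log^2n)$. CountSketch matches this bound. ∎

### 6.3 Sampling

*Proof of the lower bound for $p=2$ in Theorem 1.1.* We plant keys at logarithmically many rates. Let
$$J=\lfloor\tfrac12\log_4\Gamma\rfloor,\qquad R=k\sum_{j=1}^J4^j\le2k\sqrt\Gamma,$$
and let $t$ be the least multiple of $r$ with $t\ge L/(kJ)$. Then $t\le2L/(kJ)$.

Choose independent uniform keys $x_1,\dots,x_R$. Independently give each a level $j_i$, equal to $j$ with probability $k4^j/R$, and put $\alpha_i=2^{-j_i}$. Each of the $t$ blocks starts with $L+R-1$ uniform keys. Choose $R$ distinct positions in the block, in uniformly random order, and overwrite the $i$-th with $x_i$ with probability $\alpha_i$.

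For large $n$, all of the following hold together with probability at least $0.8$.

- The planted keys are distinct, since $R^2=o(n)$.
- $\sum_i\alpha_i^2\in[kJ/2,\,2kJ]$, since this sum has mean $kJ$ and variance at most $k$.
- Each $x_i$ is planted between $t\alpha_i/2$ and $2t\alpha_i$ times, by a Chernoff bound and $t\alpha_i\ge n^{0.4}$.
- The frequency vector before overwriting has squared norm at most $40tL\le40kJt^2$.

In that case $\|\nu\|_2^2\le96kJt^2$. A $\gamma$-sample therefore includes $x_i$ with probability at least $\gamma\alpha_i^2/(384J)$. Consequently
$$\sum_i\Pr[x_i\in S]\ge\gamma k/1000. \tag{7}$$

By symmetry, the left side equals $\sum_jk4^j\Pr[x_R\in S\mid j_R=j]$. Fix the shared randomness and the pairs $(x_i,j_i)$ for $i<R$. In each block, regard the first $R-1$ chosen positions and their final contents as part of the block's own random string. This defines a block procedure on the other $L$ positions, in which $x_R$ is planted at rate $2^{-j}$.

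The procedure does not depend on $j$, so the same numbers $\chi_x$ serve every level. Theorem 6.1 gives
$$\sum_jk4^j\Pr[x_R\in S\mid j_R=j]\le k\sum_j4^j\Pr_x[\chi_x\ge4^j\ln n]+O(R/\Gamma)\le\frac{4k\,\mathsf E_x\chi_x}{3\ln n}+o(k).$$
Since $\mathsf E_x\chi_x\lesssim s/(kJ\ln n)$, averaging and comparing with (7) yields $s\gtrsim kJ\ln^2n\gtrsim k\log^3n$. ∎

*Proof of the lower bound for $p<2$ in Theorem 1.1.* Take $k$ independent uniform keys, each with value $1$. They are distinct with probability $1-o(1)$. So a $\gamma$-sample contains at least $\gamma k/2$ of them with probability at least $\gamma/3$.

For fixed shared randomness and output coins, there are at most $2^s$ possible outputs. Each contains that many of the keys with probability at most $2^k(k/n)^{\gamma k/2}$. Hence $s=\Omega(k\log n)$. ∎

**Remark 6.2.** For fixed $p>2$, plant one key at rate $1$ with $t\approx Ln^{-c}$, where $c>0$ is small enough that $t^p\ge tL$ and $c\le1/50$. The random keys have expected $p$-th moment $O(tL)$, so the planted key has a constant share of $\|\nu\|_p^p$ with constant probability. Theorem 6.1 then gives $s=n^{\Omega(1)}$ even for one sample. Thus sketches of $O(k)$ words exist exactly for $p<2$.

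## 7 Conclusion

We determined the size of composable sampling sketches for every moment $0<p\le2$, and of composable sketches for $\ell_2$ heavy hitters. Below the second moment, the sketch can be as small as the sample, as it is for concave sublinear functions. At the second moment, linear sketches are optimal even without deletions. It remains open whether the optimal size for $1<p<2$ can be attained with exact sampling probabilities, with fast queries, or with short hash seeds.

## A Proofs Deferred from Section 2

*Proof of Lemma 2.3.* For $0<\lambda\le1/B$, the inequality $e^y\le1+y+y^2$ on $[-1,1]$ gives $\ln\mathsf E\exp(\lambda\sum_j\psi_j)\le\lambda^2N\sigma^2$. By the variational formula for KL divergence,
$$\mathsf E\Big[\sum_j\psi_j\Big|Z=z\Big]\le\kappa(z)/\lambda+\lambda N\sigma^2.$$
Taking $\lambda=\min\{1/B,\sqrt{\kappa(z)/(N\sigma^2)}\}$, or a limit in degenerate cases, proves (a).

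For (b), apply (a) for each $z$ in the direction of the conditional mean, then square and average. It remains to check that $\mathsf E\kappa(Z)^2\lesssim s^2$. We have $\kappa(z)\le\ln(1/\Pr[Z=z])$. The right side exceeds $s+y$ with probability at most $2^se^{-s-y}\le e^{-y}$. ∎

*Proof of Lemma 2.4.* Let $\Lambda=1+u+w$. Call an outcome *bad* if $|w|>1+|u|$, and *good* otherwise. On bad outcomes $\Lambda\le2|w|$ and $|w|>1$. So $P'(\text{bad})\le2\eta$ and $P(\text{bad})\le\eta$.

On good outcomes $w^2\le|w|+|u||w|$, which implies $w^2\le2|w|+u^2$. Hence $(\Lambda-1)^2\le4u^2+4|w|$ there, and
$$\mathsf E_P[\Lambda^2\mathbf1_{\rm good}]=\mathsf E_P[(\Lambda-1)^2\mathbf1_{\rm good}]+2P'(\text{good})-P(\text{good})\le1+4\chi+5\eta.$$
Under $P'^K$, some draw is bad with probability at most $2K\eta$. By Cauchy–Schwarz, the probability that $\mathcal E$ occurs and all draws are good is at most $(1+4\chi+5\eta)^{K/2}\sqrt{P^K(\mathcal E)}$. ∎

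## B Proof Deferred from Section 3

*Proof of Theorem 3.1.* Put $\xi_j=\xi(X_j)$. Extend the process to all integers $j$ by setting $\xi_j=0$ and leaving the state unchanged at steps outside $[1,L]$. For $a<b$ define
$$S(a,b)=\sum_{a<j\le b}\xi_j,\qquad v(a,b)=\mathsf E\big\|\mathsf E[S(a,b)\mid M_a,M_b]\big\|^2.$$
We must bound $v(0,L)$.

First, $v$ is subadditive. Cut $(0,L]$ into consecutive windows and condition on the states at all the cuts. The law of the inputs in a window then depends only on the states at its two ends. The conditional means of the window sums are martingale differences, so they are orthogonal. By Jensen's inequality, $v(0,L)$ is at most the sum of $v$ over the windows. Averaging over the offsets of windows of length $w\le L$ gives
$$v(0,L)\le V(w):=\frac1w\sum_{b=1}^{2L}v(b-w,b). \tag{8}$$

Next let $a<a'<b$ and split $S(a,b)=S(a,a')+S(a',b)$. The conditional mean of $S(a',b)$ given $(M_a,M_{a'},M_b)$ depends only on $(M_{a'},M_b)$. So its conditional mean given $(M_a,M_b)$ has second moment at most $v(a',b)$.

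For $S(a,a')$, apply Lemma 2.3(b) conditionally on $M_a$, with $Z=M_b$. The relevant information is
$$I(X_{a+1},\dots,X_{a'};M_b\mid M_a)=H(M_b\mid M_a)-H(M_b\mid M_{a'}).$$
For an absolute constant $C$, we obtain
$$v(a,b)\le2v(a',b)+C(b-a)\big(H(M_b\mid M_a)-H(M_b\mid M_{a'})\big)+CB^2s^2.$$

Let $w_i=4^i\lceil\sqrt L\rceil$, and let $J\gtrsim\ln L$ be the largest index with $w_J\le L$. Take $a=b-w_i$ and $a'=b-w_{i-1}$, sum over $b$, and divide by $w_i$. Since $B^2s\le w_0$,
$$V(w_i)\le\tfrac12V(w_{i-1})+C\sum_{b=1}^{2L}\big(H(M_b\mid M_{b-w_i})-H(M_b\mid M_{b-w_{i-1}})\big)+2C\,4^{-i}Ls.$$
When we sum over $i=1,\dots,J$, the entropies telescope to at most $s$ for each $b$. Also $V(w_0)\lesssim Ls$, directly from Lemma 2.3(b). Thus $\sum_{i=1}^JV(w_i)\lesssim Ls$. By (8), $J\,v(0,L)\lesssim Ls$. ∎

## C Proofs Deferred from Section 4

**Lemma C.1.** *There are a number $N$ with $m\le N\le n^{O(1)}$ and a random $25\times n$ integer matrix $G$, with entries of magnitude $n^{O(1)}$, that have the following property. Fix a merge tree and let $U=N\|\nu\|_2$. With probability at least $0.9$, all nodes $u,v$, including empty ones, satisfy*
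$$\delta^2U\lesssim\|G(\nu^v-\nu^u)\|_\infty\lesssim\delta^{1/2}U,\qquad\text{where }\delta=\|\nu^v-\nu^u\|_2/\|\nu\|_2.$$

*Proof.* Let $T$ consist of $0$ and the vectors $\nu^v/\|\nu\|_2$. Its diameter is at most $1$. Fix $0<\rho\le1$. By (1), among the nodes whose normalized vector has norm at least $\rho$, at most $\rho^{-2}$ are minimal in the tree order. So all of these nodes lie on at most $\rho^{-2}$ paths to the root.

On such a path, squared distances are at most differences of squared norms, again by (1). Hence $\rho^{-2}+1$ points cover the path within distance $\rho$. Therefore $T$ has a $2^{-j}$-net $T_j\subseteq T$ of size at most $3\cdot16^j$. Write $y_j$ for the point of $T_j$ nearest to $y$.

Let $G_0$ have independent standard Gaussian entries. By a union bound, with probability at least $0.98$,
$$\|G_0(y-y')\|_\infty\lesssim\sqrt{j+1}\,\|y-y'\|_2\quad\text{for all }j\ge0\text{ and }y,y'\in T_j\cup T_{j+1}.$$
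Summing along $y_j,y_{j+1},\dots$ gives $\|G_0(y-y_j)\|_\infty\lesssim2^{-j}\sqrt{j+1}$ for every $y\in T$. For points at distance $\delta$, taking $2^{-j}\approx\delta$ yields $\|G_0(y-y')\|_\infty\lesssim\delta^{1/2}$.

Now consider two points of $T_j$ at distance at least $2^{-j/2}$. Their images are within $2^{-0.9j}$ in $\ell_\infty$ with probability at most $(2^{-0.4j})^{25}=2^{-10j}$. There are at most $9\cdot2^{8j}$ pairs. For a large constant $j_0$, with probability at least $0.98$ this happens for no pair and no $j\ge j_0$.

Given $y,y'\in T$ at distance $\delta>0$, choose the least $j\ge j_0$ with $2^{-j/2}\le\delta/2$. Then $\|y_j-y'_j\|_2\ge2^{-j/2}$, so
$$\|G_0(y-y')\|_\infty\ge2^{-0.9j}-O(2^{-j}\sqrt{j+1})\ge2^{-j}\gtrsim\delta^2.$$

Finally, take $N=Cm^2$ for a large constant $C$. Obtain $G$ by rounding $NG_0$ to integers and truncating the entries at $\pm Nn$. Truncation occurs with probability $o(1)$. Rounding changes $G(\nu^v-\nu^u)$ by at most $m$ in $\ell_\infty$. This is negligible, because a nonzero difference has $\delta^2U\ge N/m=Cm$. ∎

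*Proof of Theorem 4.1.* A node $v$ stores $G\nu^v$ exactly, the integer $W_v$, and an *anchor* $A_a\in2^a\mathbb Z^{25}$ for each scale $a=0,\dots,O(\log n)$. The scales cover all possible values of $\|G\nu^v\|_\infty$.

A leaf starts with $W=1$ and zero anchors. An internal node starts with the sum of its children's values of $W$ and with the anchors of its heavy child. Then, for each $a$ with $\|G\nu^v-A_a\|_\infty\ge2^{a+1}$, the node performs a *tick*:
$$A_a\leftarrow2^a\lfloor G\nu^v/2^a\rfloor,\qquad W_v\leftarrow W_v+2^{5a}.$$
Afterwards every anchor is within distance less than $2^{a+1}$ of $G\nu^v$, so it can be stored as an offset in $O(1)$ bits. The structure takes $O(\log n)$ bits and $W_v\le n^{O(1)}$.

Assume the event of Lemma C.1. Let $u$ precede $v$ on a heavy path, and put $D=\|G(\nu^v-\nu^u)\|_\infty$. If $D\ge2^{a+2}$, the two nodes cannot have the same anchor at scale $a$. A tick at that scale then occurs after $u$, so $W_v-W_u\ge2^{5a}$. Since also $W_v-W_u\ge1$, we get $D\le8(W_v-W_u)^{1/5}$. The lower bound of Lemma C.1 gives
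$$\|\nu^v-\nu^u\|_2\lesssim\|\nu\|_2\big((W_v-W_u)/U^5\big)^{1/10}.$$

It remains to show that $W_{\rm root}\lesssim U^5$. Consider a tick at scale $a$ at a node $v$. Let $u$ be the node of the previous tick at that scale on the same heavy path, or the empty node if there is none. Then $\|G(\nu^v-\nu^u)\|_\infty>2^a$. By the upper bound of Lemma C.1,
$$2^a\lesssim U\qquad\text{and}\qquad\|\nu^v-\nu^u\|_2\gtrsim(2^a/U)^2\|\nu\|_2.$$

Charge the tick to the elements below $v$ but not below $u$. Ticks with the same $a$ and the same $\lfloor\log_2W_v\rfloor$ are charged to disjoint sets. On a single heavy path this is clear. If ticks on different paths share an element, one node lies below the other across a light edge, and their values of $W$ differ by a factor of at least two.

By (1), there are $O((U/2^a)^4)$ ticks for each such pair of values. Moreover, $\lfloor\log_2W_v\rfloor$ lies between $5a$ and $\log_2W_{\rm root}$. Writing $\log^+=\max\{0,\log\}$, we obtain
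$$W_{\rm root}\lesssim m+\sum_{a:\,2^a\lesssim U}2^aU^4\Big(1+\log^+\frac{W_{\rm root}}{2^{5a}}\Big)\lesssim U^5\Big(1+\log^+\frac{W_{\rm root}}{U^5}\Big).$$
This forces $W_{\rm root}\lesssim U^5$ and proves (2). ∎
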